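\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb}

\numberwithin{equation}{section}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}

\newtheorem*{itheorem}{Theorem}

\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}
\newtheorem{definition}[equation]{Definition}
\newtheorem{observation}[equation]{Observation}
\newtheorem{notation}[equation]{Notation}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\tens}{\otimes}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\ch}{\operatorname{ch}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title{Vector bundles with prescribed class in $K$-theory}
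\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that on a quasi-projective variety of dimension $n$ every element of the
Grothendieck group of rank greater than $n$ is the class of a vector bundle.
The same holds in rank $n$ if $n$ is even or $n\leq 5$. This solves the
algebraization problem for topological vector bundles in the stable range, with
the exception of rank $n$ in odd dimension $n\geq 7$. In particular, in these ranks
every topological vector bundle on $\P^n$ is algebraic, and the Schwarzenberger
conditions are the only restrictions on the Chern classes.
The bundles are obtained by realizing geometrically certain relations between
Adams operations.
\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be an algebraically closed field. By a \emph{variety} we mean a connected
quasi-projective scheme over $k$, possibly singular. Write $K_0(X)$ for the
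Grothendieck group of vector bundles on a variety $X$ of dimension $n\geq 1$.
If $X$ is affine, Serre's splitting theorem \cite{Serre} implies that every element
of $K_0(X)$ of rank at least $n$ is the class of a vector bundle. The proof
consists in splitting off trivial summands. It does not apply to a projective variety,
where a bundle of large rank may have no sections at all.

Over $\C$ this question is the stable part of the \emph{algebraization problem}:
which topological complex vector bundles on $X(\C)$ come from algebraic ones?
Indeed, a topological bundle of rank at least $n$ is determined by its class in
topological $K$-theory. The problem has been studied most for $X=\P^n$; see
\cite{Hartshorne}, \cite[Chapter I, \S 6]{OSS} and the survey \cite{AF}.
For projective varieties the following results are classical:

\smallskip

\noindent $\bullet$ On a smooth surface a topological bundle is algebraic if and
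only if its first Chern class is algebraic (Schwarzenberger \cite{Schw61}).

\noindent $\bullet$ On $\P^3$ all topological bundles are algebraic. This is due to
Horrocks \cite{Horrocks68} and Atiyah--Rees \cite{AR} in rank $2$, and to Vogelaar
\cite{Vogelaar} in rank $3$.

\noindent $\bullet$ On a smooth threefold a topological bundle is algebraic if and
only if its Chern classes are algebraic (B\u anic\u a--Putinar \cite{BP}).

\smallskip

These results rest on constructions of bundles from points and curves. To the best of our
knowledge, for $n\geq 4$ the problem was open on $\P^n$ in every rank $r\geq 2$.
It is elementary that a topological bundle on $\P^n$ becomes algebraic after adding
a trivial bundle, but the rank produced in this way depends on the Chern classes. Motivic
homotopy theory gives obstructions and existence results on affine varieties
(see \cite{AFH} and \cite{AF}). For a projective variety, however, it produces bundles only on
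an affine bundle over it.

Let us say that a pair of integers $(n,r)$ is \emph{admissible} if
\[
r>n,\qquad\text{or}\qquad r=n\ \text{ and $n$ is even or $n\leq 5$}.
\]
Our main result is the following.

\begin{itheorem}
Let $X$ be a variety of dimension $n$. If the pair $(n,r)$ is admissible, then every
element of rank $r$ in $K_0(X)$ is the class of a vector bundle.
\end{itheorem}

The statement is false for every $r<n$ when $X$ is smooth and projective, since there are
elements of any rank with nonzero $n$-th Chern class. Thus the range is optimal if $n$
is even or $n\leq 5$. For odd $n\geq 7$ the single value $r=n$ remains, and we do not
settle it (see Remark \ref{oddcase}).

\begin{itheorem}
Let $X$ be a complex variety of dimension $n$ and let $(n,r)$ be admissible. A topological
vector bundle of rank $r$ on $X(\C)$ is algebraic if and only if its class lies in the
image of $K_0(X)\to K^0(X(\C))$. In particular, if $X$ is a projective space,
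a Grassmannian, a flag variety or a smooth projective toric variety, then all topological
bundles of rank $r$ are algebraic.
\end{itheorem}

The Chern classes of a vector bundle on $\P^n$ satisfy the congruences found by
Schwarzenberger \cite{Schw66}. Thomas \cite{Thomas} proved that these suffice for the
existence of a topological bundle of rank $n$. We show that they suffice for the existence of an algebraic one.

\begin{itheorem}
Let $(n,r)$ be admissible and let $c_1,\ldots,c_n$ be integers. Write
\[
1+c_1h+\ldots+c_nh^n=(1+x_1h)\cdots(1+x_nh),\qquad x_j\in\C.
\]
There is an algebraic vector bundle of rank $r$ on $\P^n$ with Chern classes
$c_1,\ldots,c_n$ if and only if $\sum_j\binom{x_j}{i}\in\Z$ for $i=1,\ldots,n$.
\end{itheorem}

The method has a parallel in the work of Merkurjev and Vishik \cite{MV} on operations in
connective $K$-theory. They encode an additive operation by a power series in one
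variable, the Adams operation $\Psi_m$ corresponding to $(1-x)^m$. They study these series
through iterated derivatives for the multiplicative group law and through
logarithmic coordinates, in which finding a combination of Adams operations with
given behavior in bounded dimension is a Vandermonde problem. We apply a similar
calculus to the powers $L^m$ of a line bundle. No theorem of \cite{MV} is needed in the proofs.

One can always add $L^m$ to a bundle $E$. One can also subtract $L^m$, by
passing to the kernel of a surjection $E\to L^m$, provided that $m$ is large and
$\rank E>n$. The point is to find relations between Adams operations
whose terms can be added and subtracted in an order that respects these two constraints.
For $r>n$ a single iterated derivative does this. Its coefficients are the signs
introduced by Prouhet \cite{Prouhet} in the problem of equal sums of powers. For $r=n$ we need one more
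construction, a version of the null correlation bundle (see \cite{OSS}), which works with
symplectic bundles. This is the source of the parity condition. The case $r=n=5$ uses a bundle
of Horrocks \cite{Horrocks78} instead.

Section \ref{adamsseries} contains the computations with Adams series. In Section
\ref{modifications} we describe the geometric constructions.
The first theorem is proved in Section \ref{large} for $r>n$ and in Section \ref{top} for
$r=n$. The other two are deduced in Section \ref{applications}.

\section{Combinations of Adams series}\label{adamsseries}

\subsection{Moments}
Let $R=\Z[z,z^{-1}]$. Under the substitution $z=1-x$ the monomial $z^a$ becomes the
Adams series $(1-x)^a$, so $R$ is the group of finite integral combinations of these
series.

\begin{definition}
For $f=\sum n_az^a\in R$ and $i\geq 0$, the \emph{$i$-th moment} of $f$ is the integer
\[
\mu_i(f)=\sum n_a a^i.
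\]
In particular, $\mu_0(f)=f(1)$.
\end{definition}

The moments are the coordinates of $f$ with respect to the series
$\lg_i(x)=\log(1-x)^i/i!$ used in \cite{MV}. In other words,
\begin{equation}\label{generating}
f(e^T)=\sum_{i\geq 0}\mu_i(f)\frac{T^i}{i!}.
\end{equation}
Consequently,
\begin{equation}\label{product}
\mu_i(fg)=\sum_{l=0}^{i}\binom{i}{l}\mu_l(f)\mu_{i-l}(g).
\end{equation}

\begin{observation}\label{divisible}
An element $f\in R$ is divisible by $(z-1)^m$ if and only if $\mu_i(f)=0$ for all
$i<m$. In this case $\mu_m(f)$ is divisible by $m!$.
\end{observation}

Indeed, if $f=(z-1)^mg$ with $g\in R$, the series $f(e^T)$ is congruent to $g(1)T^m$ modulo
$T^{m+1}$. If $g(1)=0$, then $g$ is divisible by $z-1$.

\subsection{Iterated derivatives}
For positive integers $w_1,\ldots,w_m$ set
\[
D(w_1,\ldots,w_m)=\prod_{j=1}^m(z^{w_j}-1)=\sum_{I}(-1)^{m-|I|}z^{w_I},
\]
where $I$ runs over the subsets of $\{1,\ldots,m\}$ and $w_I=\sum_{j\in I}w_j$.
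Up to sign, this is the iterated partial derivative $\partial^{m-1}(1-x)$ of \cite{MV}
evaluated at the points $x_j=1-z^{w_j}$. For $m=0$ we put $D=1$.

\begin{lemma}\label{derivative}
Let $D=D(w_1,\ldots,w_m)$, where all $w_j\leq M$, and let $w=w_1\cdots w_m$. Then
$\mu_i(D)=0$ for $i<m$, $\mu_m(D)=m!\,w$, and
\[
0\leq\mu_i(D)\leq m^i\,w\,M^{i-m}\quad\text{for }i>m.
\]
\end{lemma}

\begin{proof}
By (\ref{generating}), $\mu_i(D)$ is the sum of the terms
$\frac{i!}{i_1!\cdots i_m!}w_1^{i_1}\cdots w_m^{i_m}$ over all positive
$i_1,\ldots,i_m$ with sum $i$. Each monomial is at most $wM^{i-m}$, and the multinomial
coefficients add up to at most $m^i$.
\end{proof}

Write $\varepsilon_a=1$ if the number of ones in the binary expansion of an integer $a\geq 0$ is even, and
$\varepsilon_a=-1$ otherwise.

\begin{lemma}\label{prouhet}
The polynomial $\sum_{0\leq a<2^{n+1}}\varepsilon_az^a$ is divisible by $(z-1)^{n+1}$,
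and $\varepsilon_0+\varepsilon_1+\ldots+\varepsilon_a\geq -1$ for every $a$.
\end{lemma}

\begin{proof}
The polynomial is equal to $(-1)^{n+1}D(1,2,4,\ldots,2^n)$. The second assertion holds
since $\varepsilon_{2b}+\varepsilon_{2b+1}=0$ for all $b$.
\end{proof}

The next proposition will allow us to turn approximate relations into exact ones.

\begin{notation}\label{setS}
Fix $n\geq 1$. For an integer $t\geq 2$ put $M=t^4$. Let $S_t$ be the set of all sums of at
most $n$ numbers, not necessarily distinct, taken from $1,t,t^2,t^3,t^4$. Then $S_t$ has at
most $6^n$ elements, it contains $0,1,\ldots,n$, and it is contained in $[0,nM]$.
\end{notation}

\begin{proposition}\label{exact}
For every $B\geq 1$ there is a constant $C$, depending only on $n$ and $B$, with the following
property. If $f\in R$ satisfies $|\mu_i(f)|\leq BM^i$ for $0\leq i<n$, then there are
integers $c_s$ with $|c_s|\leq Ct$ such that
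\[
f\equiv\sum_{s\in S_t}c_sz^s\pmod{(z-1)^n}.
\]
\end{proposition}

\begin{proof}
Put $B_m=(1+n^n)^mB$. We construct $f=f_0,f_1,\ldots,f_n$ in $R$ such that $f_m$ is
divisible by $(z-1)^m$ and $|\mu_i(f_m)|\leq B_mM^i$ for all $i<n$.

Suppose that $f_m$ is given and $m<n$. By Observation \ref{divisible},
$\mu_m(f_m)=m!\,b$ for an integer $b$, and $|b|\leq B_mt^{4m}$. Expanding $|b|$ in base $t$, we
can write
\[
b=\sum_{l=0}^{4m}b_lt^l,\qquad \sum_{l=0}^{4m}|b_l|\,t^l=|b|,
\]
with $|b_l|<t$ for $l<4m$ and $|b_{4m}|\leq B_m$. For each $l$ choose $m$ numbers from
$1,t,\ldots,t^4$ with product $t^l$, and let $D_l$ be the corresponding iterated
derivative. Set
\[
f_{m+1}=f_m-\sum_l b_lD_l.
\]
By Lemma \ref{derivative}, the moments of $f_{m+1}$ of order at most $m$ vanish, and for
$m<i<n$ we have
\[
|\mu_i(f_{m+1})|\leq B_mM^i+m^i\,|b|\,M^{i-m}\leq B_{m+1}M^i.
\]
This completes the construction.

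All exponents occurring in $D_l$ belong to $S_t$, and its coefficients are at most $2^m$ in absolute
value. Hence $f-f_n$ has the required form.
\end{proof}

\section{Modifications of vector bundles}\label{modifications}

Throughout this section $X$ is a variety of dimension $n$ and $L$ is a line bundle on
$X$ generated by global sections. We write $E(a)$ for $E\tens L^a$. For $f\in R$ we denote by
$f(L)\in K_0(X)$ the value of $f$ at the class of $L$.

\subsection{General sections}
We recall Serre's general position argument.

\begin{lemma}\label{serre}
A globally generated vector bundle $E$ of rank greater than $n$ has a nowhere vanishing
section.
\end{lemma}

\begin{proof}
Let $U$ be a finite-dimensional space of sections generating $E$. The pairs
$(x,s)\in X\times U$ with $s(x)=0$ form a vector bundle over $X$ of rank
$\dim U-\rank E$. Its total space has dimension less than $\dim U$, so it does not dominate $U$.
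\end{proof}

\begin{corollary}\label{nilpotent}
If $f\in R$ is divisible by $(z-1)^{n+1}$, then $f(L)=0$.
\end{corollary}

\begin{proof}
The Koszul complex of a nowhere vanishing section of $L^{\oplus(n+1)}$ is exact. Therefore
$(1-[L]^{-1})^{n+1}=0$.
\end{proof}

\begin{definition}
A vector bundle $E$ is \emph{bounded by $a$} if $E^\vee(a)$ is globally generated.
It has \emph{width at most $a$} if both $E$ and $E^\vee$ are bounded by $a$.
\end{definition}

A bundle bounded by $a$ is bounded by every larger integer. The line bundle $L^a$ is bounded
by $a$. Direct sums and subbundles of bundles bounded by $a$ are bounded by $a$.

\begin{lemma}\label{subtract}
Let $E$ be a vector bundle.
\begin{enumerate}
\item If $\rank E>n$ and $E$ is bounded by $a$, then there is a surjection $E\to L^a$.
Its kernel is bounded by $a$.
\item If $E(b)$ is globally generated and $E'$ is the kernel of a surjection
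$E\to L^a$, then $E'(a+2b)$ is globally generated.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1) apply Lemma \ref{serre} to $E^\vee(a)$. For (2) note that the Koszul
differential maps $(\Lambda^2E)(-a)$ onto $E'$, and $(\Lambda^2E)(2b)$ is globally generated.
\end{proof}

\subsection{Modifications in rank $n$}

\begin{notation}
For integers $\sigma$ and $e$ with $|e|\leq\sigma$ set
\[
\varphi_{\sigma,e}=
\begin{cases}
z^{\sigma+e}-z^{\sigma}, & \text{if }e\leq 0;\\
z^{-\sigma+e}-z^{-\sigma}, & \text{if }e>0,
\end{cases}
\qquad
\psi_{\sigma,e}=z^{\sigma+e}+z^{-\sigma-e}-z^{\sigma}-z^{-\sigma}.
\]
\end{notation}

\begin{proposition}\label{onesided}
Let $E$ be a vector bundle of rank $n$ and width at most $\sigma$, and let $|e|\leq\sigma$.
Then $[E]+\varphi_{\sigma,e}(L)$ is the class of a vector bundle of width at most $3\sigma$.
\end{proposition}

\begin{proof}
Suppose first that $e\leq 0$. The bundle $E\oplus L^{\sigma+e}$ has rank $n+1$ and width at
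most $\sigma$. By Lemma \ref{subtract}, it surjects onto $L^\sigma$, and the kernel has width
at most $3\sigma$. If $e>0$, apply this to $E^\vee$ and $-e$, and pass to the dual bundle.
\end{proof}

In $\varphi_{\sigma,e}$ the exponent of the added term is never farther from $0$ than the exponent
of the subtracted term. For symplectic bundles, that is, bundles with a nondegenerate
alternating form with values in $\cO_X$, this restriction disappears.

\begin{proposition}\label{symplectic}
Let $E$ be a symplectic bundle of rank $n$ and width at most $\sigma$, and let
$|e|\leq\sigma$. Then $[E]+\psi_{\sigma,e}(L)$ is the class of a symplectic bundle of width
at most $5\sigma$.
\end{proposition}

\begin{proof}
Put $a=\sigma+e$, so that $0\leq a\leq 2\sigma$. Let $F$ be the orthogonal sum of $E$ and the
hyperbolic plane $L^a\oplus L^{-a}$. The bundle $(E\oplus L^a)(\sigma)$ is globally generated
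and has rank $n+1$. By Lemma \ref{serre}, there is a line subbundle
\[
N\simeq L^{-\sigma}\subset E\oplus L^a\subset F.
\]
As the form is alternating, $N\subset N^\perp$. Moreover, $F/N^\perp\simeq L^\sigma$. Hence
$E'=N^\perp/N$ is a symplectic bundle with the required class.

The bundle $F(2\sigma)$ is globally generated. By Lemma \ref{subtract}(2), so is
$N^\perp(5\sigma)$, and therefore so is $E'(5\sigma)$. Finally, $E'$ is isomorphic to its dual.
\end{proof}

\section{Classes of rank greater than $n$}\label{large}

Let $X$ be a variety of dimension $n$. Given finitely many vector bundles on $X$, a large power $L$ of an
ample line bundle is globally generated and makes all of them of width at most $1$.

\begin{lemma}\label{stable}
Every element of $K_0(X)$ has the form $[E]-N$, where $E$ is a vector bundle and $N\geq 0$ is an
integer.
\end{lemma}

\begin{proof}
It suffices to treat the element $-[F]$ for a vector bundle $F$. Choose a globally generated $L$ such that
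$F\tens L$ is globally generated. There are exact sequences of vector bundles
\[
0\to F'\to (L^{-1})^{\oplus m}\to F\to 0,\qquad
0\to L^{-1}\to\cO_X^{\oplus(n+1)}\to Q\to 0.
\]
They give $-[F]=[F'\oplus Q^{\oplus m}]-m(n+1)$.
\end{proof}

\begin{theorem}\label{mainone}
Every element of $K_0(X)$ of rank $r>n$ is the class of a vector bundle.
\end{theorem}

\begin{proof}
By Lemma \ref{stable} and induction on $N$, it is enough to show that $[E]-1$ is the class of a vector bundle
whenever $E$ is a vector bundle of rank $r+1$ with $r>n$.

Choose a globally generated $L$ such that $E$ is bounded by $1$, and put $E_0=E$. For
$a=1,\ldots,2^{n+1}-1$ we construct a bundle $E_a$, bounded by $a$, such that
\[
[E_a]=[E]-1+\sum_{b=0}^{a}\varepsilon_b[L^b].
\]
The bundle $E_{a-1}$ is bounded by $a$. If $\varepsilon_a=1$, set $E_a=E_{a-1}\oplus L^a$.
If $\varepsilon_a=-1$, then by Lemma \ref{prouhet},
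\[
\rank E_{a-1}=r+(\varepsilon_0+\ldots+\varepsilon_a)+1\geq r>n.
\]
In this case we define $E_a$ to be the kernel of a surjection $E_{a-1}\to L^a$, which exists by
Lemma \ref{subtract}(1).

By Lemma \ref{prouhet} and Corollary \ref{nilpotent}, the last bundle of the sequence has class
$[E]-1$.
\end{proof}

\section{Classes of rank $n$}\label{top}

In this section $n$ is even or $n\leq 5$. We use Notation \ref{setS} with a large integer
$t$, so $M=t^4$. Set
\[
p=\lfloor n/2\rfloor,\qquad \sigma_j=5^jM\quad (j=1,\ldots,n+1).
\]
The constants in the symbols $O(\cdot)$ do not depend on $t$.

\begin{definition}
An element $f\in R$ with $f(1)=0$ is \emph{realizable with width $w$} if, for every variety $X$ of
dimension $n$ and every globally generated line bundle $L$ on $X$, the element $n+f(L)$ is
the class of a vector bundle of width at most $w$.
\end{definition}

Let $\sigma$ be one of the $\sigma_j$ and let $e=O(t^2)$. Then $|e|\leq\sigma$ for large $t$, and
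$e^2=O(M)$. The binomial formula gives, for $1\leq i\leq n$,
\begin{equation}\label{phimoments}
\mu_i(\varphi_{\sigma,e})=
\begin{cases}
i\,e\,\sigma^{i-1}+O(M^{i-1}), & \text{if $i$ is odd};\\
-i\,|e|\,\sigma^{i-1}+O(M^{i-1}), & \text{if $i$ is even},
\end{cases}
\end{equation}
\begin{equation}\label{psimoments}
\mu_i(\psi_{\sigma,e})=
\begin{cases}
0, & \text{if $i$ is odd};\\
2i\,e\,\sigma^{i-1}+O(M^{i-1}), & \text{if $i$ is even}.
\end{cases}
\end{equation}
Thus Proposition \ref{onesided} moves the odd moments in both directions, but up to the error terms it only
decreases the even ones. For this reason we prescribe the even moments first.

\subsection{Even moments}

\begin{proposition}\label{even}
Suppose that for every large $t$ and every even $i$ with $2\leq i\leq n$ we are given a real number
$\beta_i$ such that
\[
\beta_i\geq t^2M^{i-1},\qquad \beta_i=O(t^2M^{i-1}).
\]
Then for all large $t$ there is $f\in R$, realizable with width $\sigma_{p+1}$, such that for
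$1\leq i\leq n$,
\[
\mu_i(f)=
\begin{cases}
0, & \text{if $i$ is odd};\\
\beta_i+O(M^{i-1}), & \text{if $i$ is even}.
\end{cases}
\]
\end{proposition}

\begin{proof}
Case $n=2p$: Consider the linear system
\[
\sum_{j=1}^{p}5^{j(i-1)}e_j=\frac{\beta_i}{2i\,M^{i-1}},\qquad i=2,4,\ldots,n.
\]
After dividing its $j$-th column by $5^j$, the matrix of the system becomes the Vandermonde matrix of the
numbers $25^j$. So it is invertible, and it does not depend on $t$. The solution therefore satisfies $e_j=O(t^2)$.
Replace the $e_j$ by the nearest integers and set
\[
f=\sum_{j=1}^p\psi_{\sigma_j,e_j}.
\]
By (\ref{psimoments}), $f$ has the required moments. Start with the trivial symplectic bundle of rank
$n$ and apply Proposition \ref{symplectic} for $j=1,\ldots,p$ in turn. The $j$-th step
takes a symplectic bundle of width at most $\sigma_j$ to one of width at most $5\sigma_j=\sigma_{j+1}$.
Hence $f$ is realizable with width $\sigma_{p+1}$.

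\smallskip

Case $n=1$: Take $f=0$.

\smallskip

Case $n=3$: Let $a=\lceil(\beta_2/2)^{1/2}\rceil=O(t^3)$ and $f=z^a+z^{-a}-2$. Then
$\mu_2(f)=2a^2=\beta_2+O(t^3)$, and the odd moments vanish. The element $f$ is realized by
$L^a\oplus L^{-a}\oplus\cO_X$, which has width at most $a$, and $a\leq M$ for large $t$.

\smallskip

Case $n=5$: There is a vector bundle $H$ of rank $3$ on $\P^5$ with total Chern class
$1+3h^2$, where $h$ is the hyperplane class. If the characteristic is not $2$, this is the parent bundle of Horrocks
\cite{Horrocks78}. In characteristic $2$ it is the direct sum of $\cO$ and a twist of the rank $2$ bundle of Tango
\cite{Tango}. Write $[H]=g(\cO(1))$ with $g\in R$. Then
$\ch(H)=\sum\mu_i(g)h^i/i!$. As the Chern roots of $H$ are $0$ and $\pm\sqrt{-3}\,h$, we get
\[
\big(\mu_0(g),\ldots,\mu_5(g)\big)=(3,0,-6,0,18,0).
\]
For positive integers $a$ and $b$ put $f=z^a+z^{-a}+g(z^b)-5$. The moments of $f$ of order
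$0,1,3,5$ vanish, and
\[
\mu_2(f)=2a^2-6b^2,\qquad \mu_4(f)=2a^4+18b^4.
\]
By Lemma \ref{serre}, six suitable sections of $L^b$ define a morphism $\pi:X\to\P^5$ with
$\pi^*\cO(1)=L^b$. The bundle $L^a\oplus L^{-a}\oplus\pi^*H$ realizes $f$ with width
$O(a+b)$.

We have $\beta_2=O(t^6)$ and $\beta_4\geq t^{14}$, so $\beta_4>\beta_2^2/2$ for large $t$.
The function $y\mapsto 2(3y+\beta_2/2)^2+18y^2$ is equal to $\beta_2^2/2$ at $y=0$ and tends to
infinity, so it takes the value $\beta_4$ at some $y>0$. Thus the equations
\[
2a^2-6b^2=\beta_2,\qquad 2a^4+18b^4=\beta_4
\]
have a solution in positive real numbers. The second equation shows that $a,b=O(t^{7/2})$.
Rounding $a$ and $b$ up to integers changes the left hand sides by $O(M)$ and $O(M^3)$,
respectively. The width is $O(t^{7/2})$, which is less than $M$ for large $t$.
\end{proof}

\subsection{An auxiliary bundle}

\begin{proposition}\label{auxiliary}
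There are an integer $u$ and integers $N_a\geq 0$ for $a\geq u$, almost all zero, such that
\begin{enumerate}
\item $N_a>n$ for $a=u,u+1,\ldots,u+n$;
\item the element $\sum_{a\geq u}N_a(z^{a+1}-z^a)$ is realizable with width $u$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $u=\sigma_{n+1}$ and
\[
f_0=t^2(z-1)\sum_{s\in S_t}z^{u+s}.
\]
For $1\leq i\leq n$ we have $\mu_i(f_0)=t^2\sum_s\big((u+s+1)^i-(u+s)^i\big)$. Therefore
\[
\mu_i(f_0)\geq t^2M^{i-1},\qquad \mu_i(f_0)=O(t^2M^{i-1}).
\]
We first find a realizable element whose moments are close to those of $f_0$.

There are $n-p$ odd integers $i$ between $1$ and $n$. For these $i$, the equations
\[
\sum_{j=p+1}^{n}5^{j(i-1)}e_j=\frac{\mu_i(f_0)}{i\,M^{i-1}}
\]
form a Vandermonde system in the numbers $25^j$. Solve it and replace the $e_j$ by the nearest integers. Then
$e_j=O(t^2)$. By (\ref{phimoments}), the element
$f_2=\sum_{j=p+1}^n\varphi_{\sigma_j,e_j}$ satisfies
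\[
\mu_i(f_2)=\mu_i(f_0)+O(M^{i-1})\quad\text{for odd }i\leq n.
\]
For even $i$ set
\[
\beta_i=\mu_i(f_0)+i\sum_{j=p+1}^n|e_j|\,\sigma_j^{i-1}.
\]
These numbers satisfy the assumptions of Proposition \ref{even}. Let $f_1$ be the element
given by that proposition, and put $f=f_1+f_2$. Applying Proposition \ref{onesided} for
$j=p+1,\ldots,n$ in turn, we see that $f$ is realizable with width $\sigma_{n+1}=u$. By
(\ref{phimoments}) and the choice of the $\beta_i$,
\[
\mu_0(f-f_0)=0,\qquad \mu_i(f-f_0)=O(M^{i-1})\quad\text{for all }1\leq i\leq n.
\]

Write $f-f_0=(z-1)g$ with $g\in R$. By (\ref{product}),
$\mu_i(f-f_0)=\sum_{l<i}\binom{i}{l}\mu_l(g)$. Induction on $i$ shows that
$\mu_i(g)=O(M^i)$ for $0\leq i<n$. Since $u=O(M)$, formula (\ref{product}) gives the same estimate for the moments of
$z^{-u}g$. By Proposition \ref{exact},
\[
z^{-u}g\equiv\sum_{s\in S_t}c_sz^s\pmod{(z-1)^n}
\]
with integers $c_s=O(t)$. Hence
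\[
f\equiv(z-1)\sum_{s\in S_t}(t^2+c_s)z^{u+s}\pmod{(z-1)^{n+1}}.
\]
By Corollary \ref{nilpotent}, the right hand side is realizable with width $u$ as well.

Fix $t$ so large that $t^2+c_s>n$ for all $s\in S_t$. Set $N_{u+s}=t^2+c_s$ for $s\in S_t$, and $N_a=0$ for all other
$a$. Condition (1) holds because $S_t$ contains $0,1,\ldots,n$.
\end{proof}

\subsection{Prescribing the class}
The bundle provided by Proposition \ref{auxiliary} can be brought to the trivial class by adding $N_a$
copies of $L^a$ and subtracting $N_a$ copies of $L^{a+1}$ for each $a$. To reach an arbitrary class,
we replace the added copies by twists of the bundles constructed in Section \ref{large}.

\begin{theorem}\label{maintwo}
Let $X$ be a variety of dimension $n$, where $n$ is even or $n\leq 5$. Then every element of
$K_0(X)$ of rank $n$ is the class of a vector bundle.
\end{theorem}

\begin{proof}
Write the given element as $n+\eta$, where $\eta$ has rank $0$. Let $u$ and $N_a$ be as in
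Proposition \ref{auxiliary}. The monomials $z^u,\ldots,z^{u+n}$ form a $\Z$-basis of
$R/(z-1)^{n+1}$. Hence there are integers $d_a$, equal to zero unless $u\leq a\leq u+n$, such that
\begin{equation}\label{unit}
\sum_a d_az^a\equiv 1\pmod{(z-1)^{n+1}}.
\end{equation}
For every $a\geq u$ choose a vector bundle $W_a$ with
\[
[W_a]=N_a+d_a\eta.
\]
If $a\leq u+n$, then $N_a>n$, and such a bundle exists by Theorem \ref{mainone}. Otherwise we take the trivial
bundle of rank $N_a$.

No line bundle has been chosen so far. We now choose a globally generated $L$ such that all
the $W_a$ are bounded by $1$. By Proposition \ref{auxiliary}, there is a vector bundle $E_u$ of
rank $n$, bounded by $u$, with
\[
[E_u]=n+\sum_a N_a\big([L^{a+1}]-[L^a]\big).
\]
Suppose that a bundle $E_a$ of rank $n$, bounded by $a$, has been constructed for some $a\geq u$. Then
$E_a\oplus W_a(a)$ has rank $n+N_a$ and is bounded by $a+1$. Applying Lemma
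\ref{subtract}(1) $N_a$ times, we obtain a bundle $E_{a+1}$ of rank $n$, bounded by $a+1$, with
\begin{align*}
[E_{a+1}]&=[E_a]+[W_a]\cdot[L^a]-N_a[L^{a+1}]\\
&=[E_a]-N_a\big([L^{a+1}]-[L^a]\big)+d_a\,\eta\cdot[L^a].
\end{align*}
For large $b$ it follows that
\[
[E_b]=n+\eta\cdot\sum_a d_a[L^a].
\]
By (\ref{unit}) and Corollary \ref{nilpotent}, this is equal to $n+\eta$.
\end{proof}

Theorems \ref{mainone} and \ref{maintwo} together give the first theorem of the introduction.

\begin{remark}\label{oddcase}
The assumption on $n$ was used only in the proof of Proposition \ref{even}. If that proposition holds for
an odd $n\geq 7$, then so does Theorem \ref{maintwo}. We do not know whether it does.
Proposition \ref{symplectic} cannot be applied to a symplectic bundle $E$ of rank $n-1$, because a general
section of $(E\oplus L^a)(\sigma)$ may then have isolated zeros.
\end{remark}

\section{Algebraization}\label{applications}

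\subsection{Topological vector bundles}
In this subsection $k=\C$. A topological complex vector bundle on $X(\C)$ is called
\emph{algebraic} if it is isomorphic to the bundle underlying an algebraic vector bundle on $X$.

\begin{theorem}\label{topological}
Let $X$ be a variety of dimension $n$ and let $(n,r)$ be admissible. A topological vector bundle
$\cE$ of rank $r$ on $X(\C)$ is algebraic if and only if $[\cE]$ lies in the image of
$K_0(X)\to K^0(X(\C))$.
\end{theorem}

\begin{proof}
The condition is clearly necessary. Suppose that $[\cE]$ is the image of $\xi\in K_0(X)$. Then $\xi$
has rank $r$. By Theorems \ref{mainone} and \ref{maintwo}, $\xi=[E]$ for an algebraic vector bundle $E$.

The space $X(\C)$ has the homotopy type of a finite complex of dimension at most $2n\leq 2r$, and
the homotopy fiber of $BU(r)\to BU$ is $2r$-connected. Hence two topological bundles of rank $r$ with the
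same class in $K^0(X(\C))$ are isomorphic. In particular, $\cE\simeq E(\C)$.
\end{proof}

In the absence of torsion the criterion can be stated in terms of Chern classes, as in
\cite{Schw61} and \cite{BP}. For a smooth projective variety $X$ write $H^*_{alg}(X)$ for the subring of
$H^*(X(\C),\Z)$ formed by the classes of algebraic cycles.

\begin{corollary}\label{chern}
Let $X$ be a smooth projective variety of dimension $n$ such that the group $H^*(X(\C),\Z)$ and its quotient by
$H^*_{alg}(X)$ are torsion free. Let $(n,r)$ be admissible. Then a topological vector bundle $\cE$ of rank
$r$ is algebraic if and only if all its Chern classes belong to $H^*_{alg}(X)$.
\end{corollary}

\begin{proof}
Chern classes of algebraic bundles are algebraic. For the converse, it suffices by Theorem \ref{topological}
to show that every $\xi\in K^0(X(\C))$ with $\ch(\xi)\in H^*_{alg}(X)\tens\Q$ comes from
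$K_0(X)$.

Since the cohomology is torsion free, the Chern character is injective, and the lowest nonzero
component of $\ch(\xi)$ is an integral class \cite[\S 2.5]{AH}. By the assumption on the quotient, this
component is the class of a cycle $\sum m_jZ_j$. By the Grothendieck--Riemann--Roch theorem, $\ch(\cO_{Z_j})$ is the sum of
$[Z_j]$ and rational algebraic classes of higher degree. Replacing $\xi$ by
$\xi-\sum m_j[\cO_{Z_j}]$, we raise the degree of the lowest component. After finitely many steps we
arrive at $0$.
\end{proof}

\begin{corollary}
Let $X$ be a smooth projective variety of dimension $n$ whose integral cohomology is torsion free and
consists of algebraic classes. If $(n,r)$ is admissible, then every topological vector bundle of rank $r$
on $X(\C)$ is algebraic. \qed
\end{corollary}

This applies to projective spaces, Grassmannians, flag varieties and smooth projective toric
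varieties, and completes the proof of the second theorem of the introduction.

\subsection{The Schwarzenberger conditions}
Now $k$ is again an arbitrary algebraically closed field. We identify the Chow ring of $\P^n$ with
$\Z[h]/(h^{n+1})$.

\begin{theorem}\label{schwarzenberger}
Let $(n,r)$ be admissible and let $c=(1+x_1h)\cdots(1+x_nh)$, with $x_j\in\C$, be a polynomial with
integer coefficients. Then $c$ is the total Chern class of a vector bundle of rank $r$ on $\P^n$
if and only if
\[
\sum_{j=1}^n\binom{x_j}{i}\in\Z\quad\text{for }i=1,\ldots,n.
\]
\end{theorem}

\begin{proof}
An element of $K_0(\P^n)$ has rank $r$ and total Chern class $c$ if and only if its Chern character
is equal to
\[
r-n+\sum_{j=1}^n e^{x_jh}=r+\sum_{i=1}^n\Big(\sum_{j=1}^n\binom{x_j}{i}\Big)(e^h-1)^i.
\]
The elements $([\cO(1)]-1)^i$ with $0\leq i\leq n$ form a basis of $K_0(\P^n)$, and their Chern characters are
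$(e^h-1)^i$. So such an element exists exactly when the stated numbers are integers. In that case
it is the class of a vector bundle by Theorems \ref{mainone} and \ref{maintwo}.
\end{proof}

\begin{example}
Let $n$ be even or $n\leq 5$, and let $m$ be any integer. Applying Theorem \ref{maintwo} to the element
$n+(-1)^{n-1}m[\cO_x]$, where $x$ is a point of $\P^n$, we obtain a vector bundle of rank $n$ on $\P^n$ with total
Chern class $1+(n-1)!\,m\,h^n$. For instance, $\P^4$ carries a bundle of rank $4$ with
$c_1=c_2=c_3=0$ and $c_4=-6$.
\end{example}

\end{document}
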